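# Einstein Metrics with a Single Killing Field on Connected Sums of $S^2\times S^2$, with an Application to Black Hole Lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct Einstein metrics of positive scalar curvature on the connected sum of $N-1$ copies of $S^2\times S^2$ for every sufficiently large $N$. We find at least $N/16$ of them. Each has exactly one Killing field up to scale and is neither toric nor Kähler. As $N\to\infty$ they collapse to a three-sphere whose metric is singular along a torus. The proof is a Lyapunov–Schmidt reduction in a space of symmetric tensors. As an application we obtain static vacuum spacetimes with positive cosmological constant, $N$ identical black holes and no cosmological horizon.

## 1 Introduction

We look for Riemannian solutions of
$$\operatorname{Ric}(g)=3g\quad\text{on}\quad M_N:=\#^{N-1}(S^2\times S^2).\tag{1}$$
These manifolds carry metrics of positive Ricci curvature [18, 1]. The classical positive Einstein metrics on closed simply connected four-manifolds live on $S^4$ and on the del Pezzo surfaces [19, 16, 4]. Each of them is Kähler or invariant under a two-torus. To our knowledge it has remained open whether a closed positive Einstein four-manifold can lack both structures.

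We show that it can. For every large $N$, problem (1) has at least $N/16$ non-isometric solutions with holonomy $SO(4)$ and a one-dimensional isometry group (Theorem 4.1). They have the form
$$g=V^2d\tau^2+g_\Sigma=g_0+h,$$
where $\Sigma$ is $S^3$ with $N$ small balls removed and the circle parametrized by $\tau$ shrinks to a point over $\partial\Sigma$. The balls are centred on a lattice in a Heegaard torus. The metric $g_0$ is explicit and close to the Riemannian Schwarzschild metric near each ball, and $h$ is small.

Broder and Lafuente [2] have recently constructed torus-invariant positive Einstein metrics on closed four-manifolds. We know their work only from the account in [12], and it may cover some or all of the manifolds $M_N$. The metrics found here are different, since they admit no isometric action of a two-torus. In [12] and [20], static solutions are obtained by adding black holes to a de Sitter or Schwarzschild–de Sitter background. There the horizons may have different surface gravities, whereas a smooth solution of (1) requires them all to agree. Our background has no horizon, and the black holes change it at leading order.

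Our scheme resembles that of Dohnal and Romani [7] for bifurcation from a simple eigenvalue. One adds a remainder to an explicit ansatz, solves for the remainder with the parameters frozen, and then solves for the parameters. The iteration runs in a symmetric subspace, where the solvability conditions that no parameter could adjust hold automatically. In [7] this keeps a frequency real. Here it keeps the metric static, makes the kernel at each black hole simple, and cancels the forces tangent to the lattice.

Other ingredients also have precedents. A lattice of necks on the Clifford torus appears in the minimal surfaces of Kapouleas and Yang [11]. Collapsing Ricci-flat metrics are built from periodic Green functions in [8, 9]. Our gauge term is a version of DeTurck's [5].

In general relativity, the idea of replacing dust by a lattice of black holes goes back to Lindquist and Wheeler [13]. Our solutions realize it exactly, for a static dust shell.

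Section 2 contains the existence result, Theorem 2.1. The simplicity of the kernel used in its proof is established in Section 3. Section 4 derives the geometric consequences and the application to black holes.

## 2 Einstein metrics near a collapsed limit

*Notation.* We write $\delta_gh=-\operatorname{div}_gh$ and $\delta_g^*X=\frac12\mathcal L_Xg$, and identify vector fields with one-forms. Let $G$ be the Einstein tensor and $\mathcal E(g):=G(g)+3g$. In dimension four $\mathcal E(g)$ is the trace reversal of $\operatorname{Ric}(g)-3g$, so (1) reads $\mathcal E(g)=0$. On a closed manifold the Bianchi identity gives
$$\int\langle\mathcal E(g),\delta_g^*X\rangle_g\,dv_g=0\qquad(g\in C^2,\ X\in C^1).\tag{2}$$
We set
$$P_g(h,X):=\mathcal E'(g)h+\delta_g^*X,\qquad A_gh:=P_g(h,\delta_gh).$$
For the Euclidean metric $g_e$ and the Schwarzschild metric $g_S$ we omit the term $3h$ and write $A_e$, $A_S$.

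These operators are elliptic. On tensors living on $\zeta^\perp$, the symbol at $\zeta$ is $h\mapsto\frac12|\zeta|^2(h-(\operatorname{tr}h)g|_{\zeta^\perp})$. On the complement it is the symbol of $\delta^*\delta$.

We fix an even cutoff $\chi$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.

*The limit space.* For $0\le s<\pi/3$ and $\varphi\in\mathbb R/2\pi\mathbb Z$ consider
$$ds^2+a_1^2d\varphi^2+a_2^2dz^2+a_3^2d\tau^2,\qquad a_1=\tfrac23\sin\tfrac{3s}2\,\cos^{-1/3}\tfrac{3s}2,\quad a_2=a_3=\cos^{2/3}\tfrac{3s}2,\tag{3}$$
cf. [14]. Put $K_i=a_i'/a_i$, $H=\sum K_i$, $v=a_1a_2a_3=\frac13\sin3s$ and $t=\tan\frac{3s}2$. Then $K_1=\frac3{2t}+\frac t2$ and $K_2=K_3=-t$. The metric is smooth at $s=0$. Its Ricci eigenvalues $-K_i'-HK_i$ and $-H'-\sum K_i^2$ all equal $3$.

Our parameters are $\theta=(s_+,s_-,\vartheta,b)$. Let $q$ be the flat metric on $\mathbb T=\mathbb R^2/\mathbb Z^2$ whose standard generators have lengths $2\pi a_1(s_\pm)$ and enclose the angle $\vartheta$. Let $e_\pm$ be the unit covectors in their directions.

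Dividing $\{s\le s_\pm\}$ by a screw motion in $(\varphi,z)$ gives a solid torus $\Omega_\pm$ with boundary $(\mathbb T,q)$, whose meridian is the corresponding generator. Thus $\Omega_+\cup\Omega_-=S^3$. Let $x_1,x_2$ be orthonormal coordinates on $\mathbb T$ and $x_3=\pm(s_\pm-s)$ on $\Omega_\pm$. After rescaling $\tau$ on each side, (3) becomes the continuous metric
$$g_*=dx_3^2+\frac{a_1(s)^2}{a_1(s_\pm)^2}\,e_\pm^2+\frac{a_2(s)^2}{a_2(s_\pm)^2}\,(q-e_\pm^2+d\tau^2).$$
With $g_e=|dx|^2+d\tau^2$ we have $g_*-g_e=|x_3|B+x_3B'+O(x_3^2)$, where $B,B'$ are constant and
$$B=\sum_\pm\Big[t_\pm(q+d\tau^2)-\tfrac32(t_\pm+t_\pm^{-1})e_\pm^2\Big].$$

Let $\mathcal C$ be the four-dimensional space spanned by $d\tau^2$ and the constant symmetric tensors on $\mathbb T$. Define
$$C_0(\theta):=B-b(d\tau^2-q)\in\mathcal C.$$
This map vanishes at the point $\theta_*$ given by $t_\pm=\sqrt{3/5}$, $\vartheta=\pi/2$, $b=2\sqrt{3/5}$.

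The zero is nondegenerate. The $d\tau^2$ component determines $b=t_++t_-$. In an orthonormal frame starting with $e_+$, the off-diagonal component is a nonzero multiple of $\sin2\vartheta$. The diagonal components are
$$2(t_++t_-)-\tfrac32(t_\pm+t_\pm^{-1})+O\big((\vartheta-\tfrac\pi2)^2\big),$$
and their Jacobian in $(t_+,t_-)$ is $\begin{pmatrix}3&2\\2&3\end{pmatrix}$.

We make two assumptions.

- **(P)** $\theta$ lies in a small fixed closed ball around $\theta_*$.
- **(L)** $\Lambda\subset\mathbb T$ is a subgroup of order $N$, and every nonzero vector of its preimage in $\mathbb R^2$ has standard length at least $\ell/4$, where $\ell:=N^{-1/2}$.

Rescaled by $\ell^{-1}$, these lattices form a precompact family. All constants below are independent of $N$, $\Lambda$ and $\theta$, and $c>0$ in an exponent may decrease from line to line.

We regard $\Lambda$ as a subset of $\{x_3=0\}$. Fix $\sigma>0$ with $4\sigma<s_\pm$. Let $r$ be the Euclidean distance to $\Lambda$ where this is less than $\sigma$, and $r=\sigma$ elsewhere. Let $\rho$ be a small fixed multiple of $\ell$ such that the balls of radius $8\rho$ about $\Lambda$ are disjoint and lie in $\{|x_3|\le\ell\}$.

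The notation $u=O(f)$ includes the bounds $|\nabla^ju|\lesssim fr^{-j}$ for the derivatives and Hölder seminorms in use. A tensor is called *symmetric* if it is invariant under translations of $\tau$, under $\tau\mapsto-\tau$, under $\Lambda$, and under the half-turn $(x_1,x_2)\mapsto-(x_1,x_2)$. All tensors and vector fields in this section are symmetric.

*The ansatz.* Put
$$\mu:=\frac{b\operatorname{area}(\mathbb T,q)}{4\pi N}\asymp\ell^2,\qquad\eta:=d\tau^2-|dx|^2,\qquad m(x_3):=(1-\chi(x_3/\ell))\,|x_3|.$$
Let $\phi$ solve $\Delta\phi=4\pi\mu\sum_{p\in\Lambda}\delta_p$ on $\mathbb T\times\mathbb R$, with $\phi-\frac b2|x_3|\to0$ at infinity. By scaling and Fourier series,
$$\phi-\tfrac b2|x_3|=O(\ell e^{-c|x_3|/\ell})\quad(|x_3|\ge\ell),\qquad\phi=-\frac\mu r+\phi_0+\phi_1\quad(r\le4\rho).$$
Here $\phi_0=O(\ell)$ is constant and $\phi_1=O(r)$ is harmonic. Near each lattice point we use the Ricci-flat metric
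$$g_S=(1+2\phi_0)\Big(\frac{1-\mu/2r}{1+\mu/2r}\Big)^2d\tau^2+(1-2\phi_0)\Big(1+\frac\mu{2r}\Big)^4|dx|^2,\qquad r\ge\mu/2.$$
It is smooth on $\mathbb R^2\times S^2$ when $\tau$ has period $\beta=8\pi\mu\sqrt{(1-2\phi_0)/(1+2\phi_0)}$.

Let $\Sigma=S^3\setminus\{r<\mu/2\}$. Our manifold is $\Sigma\times\mathbb R/\beta\mathbb Z$ with the circles over $\partial\Sigma$ collapsed, that is, $\partial(\Sigma\times D^2)$. Since $\Sigma\times D^2$ is a boundary connected sum of $N-1$ copies of $S^2\times D^3$, this manifold is $M_N$.

Let $k$ be a $\mathbb T$-invariant tensor, smooth up to $x_3=0$ from both sides, with $k=|x_3|C+x_3C'+O(x_3^2)$. Its *rounding* is
$$k^\ell:=(1-\chi(r/\mu))\,x_3C'+(1-\chi(x_3/\ell))\,(k-x_3C').\tag{4}$$
It equals $k$ for $|x_3|\ge2\ell$. Define
$$g_1=g_e+(g_*-g_e)^\ell+\chi(x_3/\sigma)(2\phi-bm)\eta,\qquad g_2=g_S+(1-\chi(r/\mu))(x_3B'+2\phi_1\eta),$$
$$g_0:=\chi(r/2\rho)\,g_2+(1-\chi(r/2\rho))\,g_1.$$
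Then $g_0=g_*$ for $|x_3|\ge2\sigma$, and $g_1-g_2=O(\ell^2)$ for $2\rho\le r\le4\rho$. Moreover,
$$\begin{aligned}g_0-g_S&=O(r)&&\text{for }r\le4\rho,\\ g_0-g_e&=O(\mu/r+r)&&\text{for }r\ge\mu,\ |x_3|\le3\sigma,\\ g_0-g_*&=O(\ell e^{-c|x_3|/\ell})&&\text{for }|x_3|\ge2\ell.\end{aligned}\tag{5}$$

Fix $\alpha\in(0,1)$. Let $\|u\|_{j,f}$ be the supremum over $x$ of $f(x)^{-1}$ times the scale-invariant $C^{j,\alpha}$ norm of $u$ on a ball about $x$ whose radius is a small fixed multiple of $r(x)$. For $r\ge\mu$ the circle is unwrapped. These rescaled balls have uniformly bounded geometry. Our weights are
$$W=\ell^{5/4}r^{-1/4}+r,\qquad U=\ell^{5/4}r^{-9/4}+r^{-1/2}.$$
We write $\|(h,X)\|=\|h\|_{2,W}+\|X\|_{1,W/r}$ for unknowns and $\|F\|=\|F\|_{0,U}$ for sources.

**Theorem 2.1.** *There are $N_0,K>0$ with the following property. If $N\ge N_0$ and $\Lambda$ satisfies (L), then there exist $\theta$ and a symmetric tensor $h$ with*
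$$|\theta-\theta_*|+\|h\|_{2,W}\le K\ell$$
*such that $g=g_0+h$ solves (1).*

**Remark 1.** The equation $C_0(\theta)=0$ is Israel's junction condition [10] for a shell of dust with surface density $b/4\pi$ on $\{x_3=0\}$. The ansatz replaces this shell by $N$ black holes of mass $\mu$.

**Remark 2.** The proof gives $g\in C^{2,\alpha}$. An Einstein metric of this regularity is real analytic in harmonic coordinates [6]. We do not estimate $N_0$.

The proof proceeds as follows. We invert the linearized equation by combining three model problems, on a flat slab, on the Schwarzschild manifold and on the solid tori. Five obstructions remain, and a contraction argument solves the nonlinear equation up to them. Four are removed by the choice of $\theta$. The fifth is the normal force on the black holes, and it vanishes by (2) once the gauge field is suitably normalized.

*Proof of Theorem 2.1.*

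**The error of the ansatz.** For $C\in\mathcal C$ let $Z(C):=G'(g_e)(mC)$. This tensor is supported in $\ell\le|x_3|\le2\ell$. Put $\nu:=(\ell/r)^2e^{-cr/\ell}$, so that $\nu\lesssim\ell U$. We claim that
$$\mathcal E(g_0)=Z(C_0(\theta))+O(\nu).\tag{6}$$

The operator $G'(g_e)$ annihilates affine tensors, tensors $f(x_3)dx_3^2$, and tensors $f\eta$ with $f$ harmonic. We distinguish three regions.

- For $r\le2\rho$, the metric $g_0$ differs from $g_S$ by a cutoff of an $O(r)$ tensor in this kernel. Hence $\mathcal E(g_0)=O(\mu/r^2)$.
- For $r\ge2\rho$ and $|x_3|\le2\ell$, we have $g_0-g_e=x_3B'+2\phi\eta+m(B-b\eta)+O(\ell^2)$. The linear terms give $Z(C_0)+O(1)$ and the nonlinear terms are $O(1)$.
- For $|x_3|\ge2\ell$, we have $\mathcal E(g_*)=0$ and $g_*-g_e=O(|x_3|)$, while $2\phi-bm$ is harmonic. Hence $\mathcal E(g_0)=O\big(\ell^{-1}|x_3|e^{-c|x_3|/\ell}\big)$.

This proves (6).

**The model problems.**

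*(a) The slab.* Let $F=O(U)$ be supported in $|x_3|\le2\sigma$. Then $A_eh=F$ has a solution, linear in $F$, with $h=O(W)$ for $|x_3|\le3\sigma$.

To see this, work on $(\mathbb T/\Lambda)\times\mathbb R$. The nonzero Fourier modes in $(x_1,x_2)$ are solved by convolution with a kernel bounded by a multiple of $|x|^{-1}e^{-c|x|/\ell}$. Indeed, near $0$ this kernel differs from the fundamental solution on $\mathbb R^3$ by $O(\ell^{-1})$. Its decay follows by shifting the contour in the variable dual to $x_3$. The convolution of this bound with $U$ is at most a multiple of $W$.

The mean $\bar F(x_3)$ satisfies $\int|\bar F|\,dx_3\lesssim1$. We solve for the zero mode by integrating twice from $x_3=0$, which gives a function bounded by a multiple of $|x_3|\lesssim W$. Since $r^2U\lesssim W$, Schauder estimates at scale $r$ give the derivative bounds.

*(b) The Schwarzschild manifold.* The function $\xi=(1+\mu^2/4r^2)x_3$ is $g_S$-harmonic. Therefore $w:=\nabla^2\xi=O(\mu/r^2)$ is trace-free, divergence-free and satisfies $A_Sw=0$. It is nonzero because $\nabla\xi$ vanishes at the poles of $\{r=\mu/2\}$ but not at infinity. Put $T:=\chi(r/\mu)w$.

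On circle-invariant tensors, $A_S$ is asymptotic to a homogeneous elliptic system on $\mathbb R^3$ with constant coefficients. We use the standard theory of such systems [15], in its Hölder form. For $0<\gamma<1$ the operator is Fredholm from weight $r^{-\gamma}$ to weight $r^{-\gamma-2}$, and its kernel is independent of $\gamma$. Its range is the annihilator of the kernel of the adjoint in weight $r^{\gamma-1}$.

The operator $A_S$ is formally self-adjoint, and by Proposition 3.1 its symmetric kernel is $\mathbb Rw$. Hence for $F=O(r^{-11/4})$ we can solve
$$A_Sh=F+\kappa T,\qquad h=O(r^{-3/4}),\quad\kappa\in\mathbb R,$$
linearly in $F$. By scaling, the constant is independent of $\mu$. On $M_N$ we let $T$ denote the sum of its copies over $\Lambda$.

*(c) The solid tori.* Let $F\in C^{0,\alpha}(\overline{\Omega_\pm})$ be $\mathbb T$-invariant and $a\in\mathbb R$. Then there is a $\mathbb T$-invariant pair $(h,X)\in C^{2,\alpha}\times C^{1,\alpha}$, linear and bounded in $(F,a)$, with
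$$P_{g_*}(h,X)=F\ \text{ in }\Omega_\pm,\qquad h=0,\quad X=a\partial_3\ \text{ on }\partial\Omega_\pm.$$

First solve $\delta\delta^*X=\delta F$ with the given boundary value. This Dirichlet problem is coercive by Korn's inequality, and Schauder theory in divergence form gives $X\in C^{1,\alpha}$. Let $S$ be the trace reversal of the divergence-free tensor $F-\delta^*X$. It remains to solve $\operatorname{Ric}'h-3h=S$.

In the coordinates of (3), symmetry leaves only the diagonal components of $S$ and $S_{\varphi z}$. Let $S_1,S_2,S_3$ be its mixed diagonal components in the directions $\varphi,z,\tau$. We take
$$h=2u_1a_1^2d\varphi^2+2u_2a_2^2dz^2+2u_3a_3^2d\tau^2+2fa_1^2\,d\varphi\,dz.$$
With $u=\sum u_i$, the components without $ds$ are equivalent to
$$(v^2u')'=-v^2\sum S_i,\qquad(vu_i')'=-v(S_i+K_iu'),\qquad(a_1^3f')'=-2a_1S_{\varphi z}.$$
We integrate from $s=0$ with zero data. Since $v=s+O(s^3)$ and $S_{\varphi z}=O(s^{1+\alpha})$, we get $u_i=c_is^2+O(s^{2+\alpha})$ and $f=O(s^{1+\alpha})$, with the corresponding Hölder bounds. So $h$ is $C^{2,\alpha}$ across the core.

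The residual has the form $R(s)ds^2$, and its trace reversal is divergence-free. This means $(v^2R)'=0$. As $R$ is bounded, $R=0$.

Finally we adjust the boundary value by homogeneous solutions. A Lie derivative of $g_*$ along a field $k(s)\partial_s$ supported near the boundary removes the $ds^2$ and $d\varphi^2$ components, because $K_1\ne0$. Adding constants to $u_2,u_3,f$ removes the others.

*(d) Transfer of (c) to $M_N$.* Suppose in (c) that $F=0$ for $|x_3|\le\sigma_1/2$, where $\sigma_1>0$ is fixed. Then $(h,X)$ is smooth up to $x_3=0$ from both sides. Let $h^\ell$ be the rounding (4), and put
$$Y_0:=\partial_3+\chi(r/2\rho)(\nabla\xi-\partial_3),\qquad X^\ell:=aY_0+(1-\chi(x_3/\ell))(X-a\partial_3).$$
Then, with constants depending on $\sigma_1$ and linearly on the size of $(F,a)$,
$$\|(h^\ell,X^\ell)\|+|C|\lesssim1,\qquad P_{g_0}(h^\ell,X^\ell)=F+Z(C)+O(\nu).\tag{7}$$
Here $C\in\mathcal C$ is the coefficient of $|x_3|$ in $h$ with its $dx_3^2$ component dropped.

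Indeed, for $|x_3|\le2\ell$ we have $h^\ell=O(r)$ and $G'(g_e)h^\ell=Z(C)+O(\nu)$ on $\{r\ge\mu\}$. By (5), replacing $g_e$ by $g_0$ costs $O(\mu/r^2+1)$. Also $\delta_{g_0}^*X^\ell=O(\mu/r^2+1)$ there. For $|x_3|\ge2\ell$ we use the last line of (5).

**Lyapunov–Schmidt decomposition.** We construct a linear map $F\mapsto(h,X,C,\kappa)$ with
$$P_{g_0}(h,X)=F+Z(C)+\kappa T,\qquad\|(h,X)\|+|C|\lesssim\|F\|.\tag{8}$$
Let $\|F\|\le1$, and put $\psi=(1-\chi(r/\mu))\chi(x_3/\sigma)$. Apply (a) to $\psi F$ and multiply the solution by $\psi$. Call the result $h_1$ and set $F'=F-A_{g_0}h_1$. By (5),
$$F'=O\big(\tfrac\mu r\,\ell^{5/4}r^{-9/4}\big)\quad(r\le2\rho),\qquad F'=O(1)\quad(r\ge\rho).$$
For a small $\sigma_1<\sigma/2$, to be fixed below, split $F'$ as
$$\chi(r/\rho)F'+\big(\chi(x_3/\sigma_1)-\chi(r/\rho)\big)F'+\big(1-\chi(x_3/\sigma_1)\big)F'.$$

The first part is $O(\ell^{5/4}\mu^{1/2}r^{-11/4})$. By (b) it is solved, modulo $T$, by a tensor
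$$h_2=O(\ell^{5/4}\mu^{1/2}r^{-3/4})=O(W).$$
We cut $h_2$ off with $\chi(r/2\rho)$. The commutator is $O(\ell^{1/2}U)$, and replacing $A_S$ by $A_{g_0}$ costs $O(\ell U)$.

The second part has norm $\lesssim\sigma_1^{1/2}$, because $U\ge r^{-1/2}$. We leave it as an error.

To the third part we apply an elliptic parametrix of $A_{g_*}$ on $\Omega_\pm$. We choose it equivariant under $\mathbb T$ and the half-turn, with kernel supported so close to the diagonal that the result vanishes for $|x_3|\le\sigma_1/2$. This gives a tensor $h_3$ bounded in $C^{2,\alpha}$ and a remainder $F''$ bounded in $C^{1,\alpha}$.

Every element of $\mathbb T$ lies within $O(\ell)$ of $\Lambda$. Hence $F''$ differs from its $\mathbb T$-average by $O(\ell)$ in $C^{0,\alpha}$. We solve for the average by (c) and (d) with $a=0$.

Pair each of $h_1$, $\chi(r/2\rho)h_2$ and $h_3$ with its image under $\delta_{g_0}$, and add the pair from (d). The sum satisfies (8) up to an error of norm at most
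$$K\sigma_1^{1/2}+K(\sigma_1)\ell^{1/2},$$
with $K$ independent of $\sigma_1$. Choosing first $\sigma_1$ and then $\ell$ small makes this less than $1/2$. A Neumann series yields (8).

We also need to prescribe one scalar quantity. Let $(h_Y,Y)$ be the pair given by (c) and (d) for $F=0$ and $a=1$. Define
$$\mathfrak f_g(X):=\frac1\beta\int_{M_N}\langle\delta_g^*X,\delta_g^*Y\rangle_g\,dv_g.$$
For $r\le2\rho$ we have $Y=\nabla\xi$, so $\delta_{g_0}^*Y=w+O(1)$. Consequently
$$\mathfrak f_{g_0}(Y)\gtrsim N\mu\asymp1.$$
Since $w$ is divergence-free for $g_S$, and $\delta\delta^*Y=0$ for $g_*$ on $\{|x_3|\ge2\ell\}$, (5) gives $\delta_{g_0}\delta_{g_0}^*Y=O(r^{-1}e^{-cr/\ell})$. Integration by parts then yields
$$|\mathfrak f_{g_0}(X)|\lesssim\|X\|_{1,W/r}\int_\Sigma Wr^{-2}e^{-cr/\ell}\,dx\lesssim\|X\|_{1,W/r}.$$

By (7) and (8), a correction of size $O(\ell)$ turns $(h_Y,Y)$ into a bounded solution of (8) with $F=0$. On this solution $\mathfrak f_{g_0}$ is still bounded below. Adding multiples of it, we obtain a linear map
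$$\mathcal R:(F,a)\mapsto(h,X,C,\kappa)$$
that satisfies the equation in (8), together with
$$\mathfrak f_{g_0}(X)=a,\qquad\|(h,X)\|+|C|\lesssim\|F\|+|a|.$$

**Fixed point argument.** For fixed $\theta$ and $g=g_0+h$ we solve
$$\mathcal E(g)+\delta_g^*X=Z(C_0(\theta)+C)+\kappa T,\qquad\mathfrak f_g(X)=0.\tag{9}$$
Write
$$\mathcal E(g)+\delta_g^*X=\mathcal E(g_0)+P_{g_0}(h,X)+Q(h,X),\qquad\mathfrak f_g(X)=\mathfrak f_{g_0}(X)+Q_1(h,X).$$
With $(h,X,C,\kappa)=\mathcal R(F,a)$, system (9) becomes
$$F=Z(C_0)-\mathcal E(g_0)-Q(h,X),\qquad a=-Q_1(h,X).\tag{10}$$

The terms of $Q$ are at least quadratic and contain at most two derivatives, $X$ counting as one. They are therefore $O(W^2r^{-2})\|(h,X)\|^2$, and $W^2r^{-2}\lesssim U$. Since $Y=O(1)$, the integrand of $Q_1$ is $O(W^2r^{-3})\|(h,X)\|^2$, and
$$\int_\Sigma W^2r^{-3}dx\lesssim N\ell^{5/2}\mu^{-1/2}+\log(1/\ell)\lesssim\ell^{-1/2}.$$
The same bounds hold for differences.

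On the ball $\|F\|+|a|\le\ell^{3/4}$, the right side of (10) is thus Lipschitz with constant $O(\ell^{1/4})$. By (6) its value at $0$ has norm $O(\ell)$. So there is a unique fixed point in this ball, and
$$\|(h,X)\|+|C|\lesssim\ell.$$

The coefficient $C=C(\theta)$ is continuous. For fixed $\Lambda$, identify the manifolds belonging to different $\theta$ by diffeomorphisms depending smoothly on $\theta$. Each operator used above then depends continuously on $\theta$ and on its argument, on bounded sets and in Hölder norms of exponent $\alpha'<\alpha$. The Neumann series converges uniformly. If $\theta_j\to\theta$, a subsequence of the fixed points converges in these weaker norms to a fixed point for $\theta$ of size $O(\ell)$. By uniqueness it is the one found above.

**The reduced problem.** The map $C_0$ is a local diffeomorphism at $\theta_*$, and $|C(\theta)|\lesssim\ell$. By Brouwer's theorem there is a $\theta$ with $|\theta-\theta_*|\lesssim\ell$ and $C_0(\theta)+C(\theta)=0$. For this $\theta$,
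$$\mathcal E(g)+\delta_g^*X=\kappa T.$$
Pair this equation with $\delta_g^*Y$. By (2) and $\mathfrak f_g(X)=0$ we get
$$\kappa\int\langle T,\delta_g^*Y\rangle_g\,dv_g=0.$$
On the support of $T$ we have $g-g_S=o(1)$ in the scaled $C^1$ norm, so $\delta_g^*Y=w+o(\mu^{-1})$. The integral is therefore positive, and $\kappa=0$.

Pairing now with $\delta_g^*X$ and using (2) again gives $\delta_g^*X=0$. Hence $\mathcal E(g)=0$. ∎

## 3 Simplicity of the kernel: the symmetric case

It remains to justify the description of the kernel used in (b). Constant rescalings allow us to take
$$g_S=V^2d\tau^2+\hat g,\qquad\hat g=(1+u)^4|dx|^2,\qquad V=\frac{1-u}{1+u},\qquad u=\frac1r,\quad r=|x|\ge1.$$
Here *symmetric* means invariant under translations and reflection of $\tau$ and under the half-turn about the $x_3$-axis.

**Proposition 3.1.** *Every symmetric solution $h=O(r^{-1/4})$ of $A_Sh=0$ is a multiple of $w$.*

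**Remark 3.** Static perturbations of the Schwarzschild metric are classically studied by separation of variables [17]. We instead linearize the conformal doubling of Bunting and Masood-ul-Alam [3].

*Proof.* The kernel does not depend on the weight in $(0,1)$, so $h=O(r^{-3/4})$. The Bianchi identity gives $\delta\delta^*\delta h=0$. Integration by parts shows that $\delta h$ is a decaying Killing field, so $\delta h=0$. Thus $\operatorname{Ric}'h=0$. Its trace gives $\Delta\operatorname{tr}h=0$, whence $\operatorname{tr}h=0$.

Write $h=2V\dot V\,d\tau^2+\dot g$. The pair $(\dot g,\dot V)$ solves the linearization of the static equations
$$V\operatorname{Ric}(\hat g)=\nabla^2V,\qquad\Delta V=0.$$
The slices $\tau=0$ and $\tau=\beta/2$ join smoothly to form $\mathbb R^3\setminus\{0\}$. The reflection exchanging them is the inversion $\iota(x)=x/r^2$. Under $\iota$, the tensors $\hat g,\dot g$ are even and the functions $V,\dot V$ are odd.

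Put $\omega_\pm=(1\pm V)/2$ and $\gamma_\pm=\omega_\pm^4\hat g$. The static equations imply that $\gamma_\pm$ is scalar-flat and that
$$4\omega_\pm^2\operatorname{Ric}(\gamma_\pm)=(1-V^2)\operatorname{Ric}(\hat g)+6\,dV\otimes dV-2|dV|^2\hat g.\tag{11}$$
For the background, $\gamma_+$ is Euclidean and both sides of (11) vanish. Let $k$ be the variation of $\gamma_+$ and $S=\operatorname{Ric}'k$. Then $S$ is trace-free.

We have $k=O(r^{-3/4})$ at infinity and $k=O(r^{-1/4})$ at the origin. So $k$ and $x\cdot\nabla k$ have square-integrable gradients, and $S=\operatorname{Ric}'k$ holds across the origin in the sense of distributions.

The right side of (11) is even in $V$. Hence the density-valued endomorphism
$$\gamma_+^{-1}S\,dv_{\gamma_+}=\omega_+^2\,\hat g^{-1}S\,dv_{\hat g}$$
is $\iota$-invariant. The trace-free part of $\gamma_+^{-1}k$ equals that of $\hat g^{-1}\dot g$ and is also invariant. On endomorphisms, $x\cdot\nabla$ is the Lie derivative along the dilation field, which $\iota$ reverses. Therefore
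$$\int_{\mathbb R^3}\langle S,x\cdot\nabla k\rangle\,dx=0.$$

The bilinear form $\mathcal B(k,k')=\int\langle G'k,k'\rangle\,dx$ is symmetric, and replacing $k$ by $k(\lambda\,\cdot)$ multiplies $\mathcal B(k,k)$ by $\lambda^{-1}$. Since $G'k=S$, we obtain
$$\mathcal B(k,k)=-2\mathcal B(k,x\cdot\nabla k)=0.$$
On the Fourier side, the vanishing of the linearized scalar curvature says that $k$ is a pure gauge term plus a transverse trace-free tensor $k^{TT}$. So $\mathcal B(k,k)=\frac12\int|\nabla k^{TT}|^2$, and we conclude that $S=0$.

In three dimensions it follows that $k=\mathcal L_J|dx|^2$ on $\{r>1/2\}$ for a smooth vector field $J$. After subtracting a rotation, $J=O(r^{1/4})$.

Subtract the Lie derivative along $J$ from $(\dot g,\dot V)$. The remaining variation fixes $\gamma_+$ and changes $u=\omega_-/\omega_+$ by a harmonic function $\dot u$. By (11) it keeps $\gamma_-=u^4\gamma_+$ Ricci-flat to first order. Thus the Hessian of the variation of $u^{-2}$ is pure trace, and
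$$\dot u=r^{-3}(c_0r^2+c_1\cdot x+c_2).$$
Harmonicity forces $c_2=0$. The term with $c_1$ is absorbed by adding a constant vector to $J$.

The term with $c_0$ changes the mass, and hence the value of $|dV|$ on $\{V=0\}$. Lie derivatives do not change this constant. Neither does $h$, because $h$ is smooth for the given period of $\tau$. So $c_0=0$.

Thus $h=\mathcal L_Jg_S$. The field $J$ is tangent to $\{r=1\}$, since $\dot V=0$ there, so it lifts to a Lipschitz field on $\mathbb R^2\times S^2$. By averaging we may assume that it is symmetric. As $h$ is trace-free and divergence-free, $\nabla^*\nabla J=0$ weakly, and $J$ is smooth.

At infinity this equation reads $\Delta_{\mathbb R^3}J=O(r^{-11/4})$. Hence $J$ tends to a constant vector, which by symmetry is a multiple of $\partial_3$. Subtracting the same multiple of $\nabla\xi$ leaves a decaying solution of $\nabla^*\nabla J=0$. It vanishes by the maximum principle, so $h\in\mathbb Rw$. ∎

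## 4 Applications to Einstein four-manifolds and black hole lattices

### 4.1 Isometries and the number of solutions

**Theorem 4.1.** *For every sufficiently large $N$, the manifold $\#^{N-1}(S^2\times S^2)$ carries at least $N/16$ pairwise non-isometric metrics with $\operatorname{Ric}(g)=3g$. Each has holonomy $SO(4)$ and a one-dimensional space of Killing fields. As $N\to\infty$ they converge in the Gromov–Hausdorff sense to $S^3$ with the spatial part of the metric $g_*$ at $\theta_*$.*

*Proof.* We use the metrics of Theorem 2.1.

**Existence of lattices.** For $j\in\mathbb Z/N\mathbb Z$ let $\Lambda_j$ be generated by $(1/N,j/N)$. These are $N$ distinct subgroups of order $N$. If $\Lambda_j$ violates (L), there are integers $a\ne0$ and $a'$ with $|a|,|a'|<\sqrt N/4$ and $aj\equiv a'\pmod N$.

For fixed $a$ and $d=\gcd(a,N)$, at most $d(\sqrt N/2d+1)\le3\sqrt N/4$ values of $j$ have this property. There are at most $\sqrt N/2$ values of $a$. So at least $5N/8$ of the groups $\Lambda_j$ satisfy (L).

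**Collapse and holonomy.** Outside $\{r\le\mu\}$ we have $|g-g_*|\lesssim\mu/r+\ell$. The components of $\{r\le\mu\}$ and the circle orbits have diameter $O(\mu)$. Together with $\theta\to\theta_*$ this gives the convergence.

By the classification of holonomy groups, a closed simply connected positive Einstein four-manifold whose holonomy is not $SO(4)$ is Kähler. It is then a del Pezzo surface and has $b_2\le9$. Here $b_2=2N-2$.

**Killing fields.** For $r\le\rho$, estimate (5) and the bound on $h$ give $|\mathrm{Rm}|\asymp\mu/r^3$ wherever $r\ll\ell$. Elsewhere $|\mathrm{Rm}|\ll\ell^{-3}$. Hence $\{|\mathrm{Rm}|\ge\ell^{-3}\}$ consists of $N$ nonempty compact clusters $D_p$, $p\in\Lambda$, contained in $\{r\lesssim\ell^{5/3}\}$. Isometries permute the clusters, and the flow of a Killing field preserves each of them.

Choose three non-collinear lattice points at mutual distance $O(\ell)$, and a point $x$ at height $x_3\asymp\ell$ above them. At scale $\ell$ the metric converges in $C^2$ to the Euclidean one away from $\Lambda$. So shortest geodesics from $x$ to the three clusters start in directions close to the Euclidean ones, and these directions are linearly independent.

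A Killing field preserves the distance to each cluster. By the first variation formula it is orthogonal to all three directions. The same applies to $\partial_\tau$. Thus every Killing field equals $f\partial_\tau$ on an open set. The Killing equation forces $f$ to be constant, and the field is a multiple of $\partial_\tau$ everywhere.

**Distinct metrics.** An isometry between the solutions for $\Lambda$ and $\Lambda'$ induces a bijection $\Phi:\Lambda\to\Lambda'$. For points at distance $O(\ell)$ it preserves flat distances up to $o(\ell)$.

Let $a,a'$ be vectors from a reduced basis of the lattice, possibly equal. The vector
$$\Phi(p+a+a')-\Phi(p+a)-\Phi(p+a')+\Phi(p)$$
has a squared length that is a fixed linear combination of the squared distances between the four points. It is therefore $o(\ell)$, and by (L) it vanishes.

So $\Phi(p)=\Phi(0)+Lp$ with $L$ linear and $L\mathbb Z^2\subset\mathbb Z^2$. Since $q$ tends to a multiple of the standard metric, the integer matrix $L$ is close to an orthogonal one. It is thus one of the eight symmetries of the square, and $\Lambda'=L\Lambda$. We obtain at least $5N/64\ge N/16$ isometry classes. ∎

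### 4.2 Static lattices of black holes

Our metrics are invariant under $\tau\mapsto-\tau$, so they have the form $V^2d\tau^2+g_\Sigma$. The Lorentzian metric $-V^2dt^2+g_\Sigma$ then also satisfies $\operatorname{Ric}=3g$.

**Corollary 4.2.** *For every sufficiently large $N$ there is a static vacuum spacetime with cosmological constant $3$ whose compact spatial slice is $S^3$ minus $N$ balls. Its boundary consists of $N$ isometric nondegenerate horizons with equal surface gravity, each of area comparable to $N^{-2}$. No nonzero Killing field of the slice preserves the lapse $V$.*

*Proof.* Smoothness of the Riemannian metric means that $V=0$ and $|dV|=2\pi/\beta$ on all of $\partial\Sigma$. The group $\Lambda$ permutes the boundary spheres transitively, and each has area $16\pi\mu^2(1+o(1))$. A Killing field of $g_\Sigma$ that preserves $V$ lifts to a Killing field of $g$ orthogonal to $\partial_\tau$. By Theorem 4.1 it vanishes. ∎
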